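# On exactness and local reflexivity of approximately finite-dimensional operator spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $\varepsilon>0$ a $(1+\varepsilon)$-exact operator space is constructed which is not locally reflexive. It is also shown that the limit of a completely isometric system of finite-dimensional C\*-algebras (or digraph algebras) need not be completely isomorphic to a subspace of an exact C\*-algebra.

&nbsp;

Many operator algebras and operator spaces are given as limits of direct systems

$$A_1\xrightarrow{\ \phi_1\ }A_2\xrightarrow{\ \phi_2\ }\cdots$$

of spaces of matrices. Laurie and Power [9] studied systems of digraph spaces, that is, spans of sets of matrix units which include the diagonal ones. They assumed each $\phi_k$ to be contractive and *regular*, meaning that it is a bimodule map for the diagonals taking matrix units to orthogonal sums of matrix units. They proved that the limit is then completely isometric to a subspace of an AF C\*-algebra, and deduced, in the essentially unital case, that its C\*-envelope is AF. One would like to know how much of this follows from approximation by matrices alone.

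The intrinsic form of such approximation is exactness [13]. An operator space $X$ is *$\lambda$-exact* if, for each $\lambda'>\lambda$, every finite-dimensional subspace of $X$ is within completely bounded Banach–Mazur distance $\lambda'$ of a subspace of a matrix algebra. It is *exact* if this holds for some $\lambda$. Kirchberg [7] showed that separable exact C\*-algebras embed completely isometrically in an AF C\*-algebra, and that exact C\*-algebras are locally reflexive in the sense of Effros and Haagerup [3]. Here $X$ is *$C$-locally reflexive* if the inclusion of each finite-dimensional subspace $F\subseteq X^{**}$ is a point-weak\* limit of maps $F\to X$ of cb-norm at most $C$. It is *locally reflexive* if this holds for some $C$.

For operator spaces, Effros, Ozawa and Ruan [4] proved that $1$-exact spaces are $1$-locally reflexive. Kirchberg and Wassermann [8] found a limit of matrix algebras with no unital completely isometric embedding in a nuclear C\*-algebra. To our knowledge two questions have remained open since then. Is every exact operator space locally reflexive? Does every separable exact space, or at least every limit of matrix algebras, embed completely *isomorphically* in an AF C\*-algebra? (See [14, Chapters 17 and 18] for background.)

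We answer both questions negatively. For every $\varepsilon>0$ there is a separable $(1+\varepsilon)$-exact space, with the completely contractive approximation property, which is not $C$-locally reflexive for any $C$ (Theorem 10). In particular an exact space need not be completely isomorphic to a $1$-exact space. Also, the embedding theorem of [9] fails, even up to complete isomorphism, once the sums of matrix units are allowed positive coefficients (Theorem 13). The converse problem for C\*-algebras was recently settled by Zhao and Dong [17], who obtained a locally reflexive C\*-algebra which is not exact. For uniform Roe algebras the two properties coincide, by a theorem of Sako [16].

Section 1 constructs a tower of finite graphs and uses it to define a sequence of matrix norms on one finite-dimensional space. The use of walls, mod $2$ coverings and random colourings comes from the constructions of spaces and groups without property A in [1] and [11], the latter building on work of Gromov. No small cancellation theory is needed here. Section 2 forms the direct limits and proves the two theorems.

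## 1. Coverings and thin subgraphs

Graphs are finite, simple and bipartite, with a specified first and second vertex class, and need not be connected. A *path* is a walk with no immediate backtracking, and $|\gamma|$ is its number of edges. On directing the edges from the first class to the second and adding loops, a graph $G$ determines a digraph algebra $A(G)$.

We shall build graphs which are, up to a scalar, averages of subgraphs with components of bounded size, although the much smaller parts of these components remain sparse.

**Definition 1.** A *walled graph* is a graph $G$ together with a finite set $W$, a reflexive symmetric relation $\sim$ on $W$, and a map assigning to each edge an element of $W$, called its *wall*. Put $\mathrm{st}(w)=\{u:u\sim w\}$. A *cell* is a connected subgraph whose walls are pairwise related and in which every closed walk uses each wall an even number of times.

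Given a walled graph $G$, a set $J\subseteq W$ and an integer $L\ge1$, we define a walled graph $G'$ covering $G$.

Write $u\approx w$ if $u\sim w$ or if $u,w\in J$, and put $\mathrm{st}^+(w)=\{u:u\approx w\}$. Thus $\mathrm{st}^+(w)=\mathrm{st}(w)$ for $w\notin J$. Let $M$ be the monoid generated by $W$ subject to $uw=wu$ for $u\approx w$. Two words are equal in $M$ precisely when they differ by interchanges of adjacent $\approx$-related letters. Such interchanges preserve the order of unrelated letters. Call an element of $M$ *reduced* if none of its words has two equal adjacent letters.

The elements which are not reduced, or have length greater than $L$, span an ideal of the monoid algebra $\mathbb F_2[M]$. The quotient is a finite ring, with the reduced elements of length at most $L$ as a basis. In this ring the elements $s_w=1+w$ are involutions. Let $Q$ be the finite group that they generate, and let $Q_w$ be the subgroup generated by $\{s_u:u\in\mathrm{st}^+(w)\}$.

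The vertex set of $G'$ is $V(G)\times Q$. An edge $vv'$ with wall $w$ lifts to an edge joining $(v,g)$ to $(v',gs_w)$ for each $g\in Q$. The wall of this edge is the pair $(w,gQ_w)$, which is well defined since $s_w\in Q_w$. Two walls $(w,gQ_w)$ and $(u,hQ_u)$ are related if $w\approx u$ and the two cosets intersect. Note that edges with distinct walls have lifts with distinct walls.

Part (c) below is a form of the Magnus expansion for partially commuting variables (compare [2]).

**Lemma 2.** *(a) If the walls of a subgraph $H\subseteq G$ are pairwise $\approx$-related, then each component of its preimage in $G'$ is a cell.*

*(b) If $H$ is a cell, then each such component maps isomorphically onto $H$.*

*(c) Let $w_1\cdots w_k$ be reduced, with $k\le L$, and suppose that $s_{w_1}\cdots s_{w_k}\in Q_{u_1}\cdots Q_{u_t}$. Then $w_1\cdots w_k=a_1\cdots a_t$ in $M$, where $a_i$ is a possibly empty word in the letters of $\mathrm{st}^+(u_i)$.*

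*Proof:* (a) Let $(v,g)$ lie in the component. For each wall $w$ of $H$, the second coordinates of all vertices of the component lie in $gQ_w$. So each edge of the component lying over $w$ has wall $(w,gQ_w)$, and these walls are pairwise related. Along a closed walk the product of the $s_w$ is $1$. Its terms of length one show that each wall is used an even number of times.

(b) The involutions belonging to the walls of $H$ commute, so their product along any closed walk in $H$ is $1$.

(c) The basis element $w_1\cdots w_k$ has coefficient $1$ in $(1+w_1)\cdots(1+w_k)$. On the other hand, each element of $Q_{u_1}\cdots Q_{u_t}$ is a sum of products $a_1\cdots a_t$ of the stated form. $\Box$

We now fix the parameters. Let $1<\mu<2$ and $0<\delta<1$. Choose an integer $p$ with $\mu^{-p}\le\delta$ and put $r=2^{-p-5}\delta^2$. Choose an integer $D\ge4$ so large that $(2r)^{p+1}D\ge1$ and

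$$\Big(1-\frac1D\Big)r-2^{2-D}-\frac{10}{(\mu-1)^2r^pD}\ \ge\ \frac r\mu. \tag{1}$$

Put $\ell_m=7^mD$ for $m\ge1$, so that $\sum_m2^{-\ell_m}<2^{-D}$.

Let $G_1$ be a $D$-regular graph of girth greater than $3\ell_1$, in which each edge is its own wall and $\sim$ is equality. Given $G_m$ and a set $J_m$ of its walls, let $G_{m+1}$ be the covering above with $J=J_m$ and $L=3\ell_{m+1}$. The sets $J_m$ will be chosen in Lemma 4.

In any $G_l$ with $l\ge m$, let $H_m$ denote the spanning subgraph formed by the edges whose image in $G_m$ has its wall in $J_m$. By Lemma 2 (a), (b) and induction on $l$,

$$\text{each component of }H_m\text{ in }G_l\text{ has at most }|V(G_{m+1})|\text{ vertices.} \tag{2}$$

Recursively, call a path in $G_l$ *$m$-bad*, where $m\le l$, if it has length $\ell_m$, lies in $H_m$, and has no $k$-bad subpath with $k<m$. Call a path *$m$-good* if it has no $k$-bad subpath with $k\le m$. Every path is $0$-good. These properties depend only on the image of the path in $G_m$.

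**Lemma 3.** *Let $w_1,\dots,w_k$ be the walls along an $(m-1)$-good path in $G_m$, where $k\le3\ell_m$. Then these walls are distinct, and $\mathrm{st}(w_i)\cap\mathrm{st}(w_j)=\emptyset$ whenever $j-i\ge\ell_m$.*

*Proof:* For $m=1$ this follows from the girth condition. Assume it for $m$, put $\ell=\ell_m$, and use the notation of the construction of $G_{m+1}$.

Consider the word $w_1\cdots w_k$ of an $m$-good path in $G_m$ of arbitrary length. Every block of $\ell$ consecutive letters contains a letter outside $J_m$. Take three adjacent blocks, and letters $u,u'\notin J_m$ from the first and third. The induction hypothesis gives

$$\mathrm{st}^+(u)\cap\mathrm{st}^+(u')=\mathrm{st}(u)\cap\mathrm{st}(u')=\emptyset.$$

Thus no set $\mathrm{st}^+(w)$ contains both $u$ and $u'$, and in particular $u\not\approx u'$. This has two consequences.

(i) Between any two occurrences of a letter $w$ there is a letter outside $\mathrm{st}^+(w)$, and so the word is reduced. Indeed, by the induction hypothesis the subpath beginning and ending with these occurrences has length greater than $3\ell$, and so it contains such a pair $u,u'$.

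(ii) If $k\ge7\ell$, then the word is not equal in $M$ to a product of three words each having its letters in a single set $\mathrm{st}^+(w)$. For take letters outside $J_m$ from the first, third, fifth and seventh blocks. Consecutive ones keep their order under interchanges and cannot lie in the same factor. So four factors are needed.

Now take an $m$-good path in $G_{m+1}$ of length $k\le3\ell_{m+1}$, with vertices $(v_0,g_0),\dots,(v_k,g_k)$. Let $w_1\cdots w_k$ be the word of its image. Its $i$th wall is $(w_i,g_{i-1}Q_{w_i})=(w_i,g_iQ_{w_i})$. For $i<j$ we have

$$g_{i-1}^{-1}g_j=s_{w_i}\cdots s_{w_j},$$

and $w_i\cdots w_j$ is reduced by (i).

If the $i$th and $j$th walls coincide, then $w_i=w_j$ and this element lies in $Q_{w_i}$. Lemma 2 (c) puts all of $w_i,\dots,w_j$ in $\mathrm{st}^+(w_i)$, contrary to (i). If both walls are related to some $(u,hQ_u)$, then the element lies in $Q_{w_i}Q_uQ_{w_j}$. Lemma 2 (c) and (ii) give $j-i+1<7\ell=\ell_{m+1}$. $\Box$

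In particular an $m$-bad path has distinct walls in $G_m$, and hence in every later graph.

**Lemma 4.** *The sets $J_m$, and integers $N(n)\ge n$, can be chosen so that for every $l$ at least $7/8$ of the vertices $v$ of $G_l$ have the following properties.*

*(a) For each $m\le l$, the number of $m$-bad paths starting at $v$ is at most $(2rD)^{\ell_m}$.*

*(b) Suppose that $N(n)\le l$, and that $\gamma$ is a path containing $v$, of length at most $\ell_n$, whose image in $G_n$ has distinct walls. Then the proportion of $m\in\{1,\dots,N(n)\}$ with $\gamma\subseteq H_m$ lies between $(1-1/D)r^{|\gamma|}$ and $(1+1/D)r^{|\gamma|}$.*

*Proof:* Choose the sets at random, together with a sequence of vertices. Let $v_1$ be uniform in $G_1$. Once $G_m$ and $v_m$ are known, put each wall of $G_m$ in $J_m$ independently with probability $r$. Then let $v_{m+1}$ be uniform in the fibre over $v_m$. Conditionally on the whole sequence $(J_m)$, each $v_l$ is uniform in $G_l$.

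By Lemma 3, the expected number of $m$-bad paths starting at $v_m$ is at most $(rD)^{\ell_m}$. By Markov's inequality, the bound in (a) fails for some $m$ with probability at most $\sum_m2^{-\ell_m}<1/16$.

Next condition on the choices up to $G_n$ and $v_n$, and let $\gamma$ be a path through $v_n$ with distinct walls. Its lift through $v_m$ has distinct walls for every $m\ge n$. Hence this lift lies in $H_m$ with probability $r^{|\gamma|}$, whatever the choices made before $J_m$. These events are therefore independent, and their frequency tends almost surely to $r^{|\gamma|}$.

By Fubini's theorem we can fix $(J_m)$ so that, for the random sequence $(v_m)$, condition (a) fails with probability at most $1/16$ and all these limits hold almost surely. For a given $n$ only finitely many paths through $v_n$ occur in (b). So we can choose $N(n)\ge n$ such that the estimate in (b) fails for this $n$ with probability at most $2^{-n}/16$. The total probability of failure is at most $1/8$. $\Box$

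Fix such a tower. Let $S=\{1,\dots,D\}\times\{1,\dots,2D\}$, and choose integers $t_k$ with $|V(G_k)|\,2^{-t_k}\le2^{-k}/8$.

**Lemma 5.** *The edges of the graphs $G_l$ can be coloured by $S$, with adjacent edges coloured differently, so that for every $l$ at least $7/8$ of the vertices $v$ of $G_l$ have the following property.*

*(c) If $k<l$ and $t_k\le\ell_l$, then no $l$-good path of length $t_k$ starting at $v$ has the same sequence of colours as a path in $G_k$.*

*Proof:* Colour the graphs in turn. For the first coordinate take a proper edge colouring with $D$ colours, which exists by König's theorem. Choose the second coordinates independently and uniformly.

There are at most $D^{t_k}$ paths from $v$ to consider, and each has distinct edges by Lemma 3. For each of them, at most $|V(G_k)|$ paths of $G_k$ have the same sequence of first coordinates. So (c) fails at $v$ with probability at most

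$$\sum_kD^{t_k}|V(G_k)|(2D)^{-t_k}\le 1/8.$$

Some colouring therefore has the required property. $\Box$

Let $Z_l$ be the subgraph of $G_l$ induced by the vertices satisfying (a), (b) and (c). At most a quarter of the vertices have been removed, so $Z_l$ contains at least half of the edges of $G_l$.

For a subgraph $z$ of some $Z_l$ and $s\in S$, let $z(s)\in A(z)$ be the sum of the matrix units belonging to the edges of colour $s$. This is a partial isometry. Identify $M_d(\mathbb C^S)$ with the space of tuples $x=(x_s)_{s\in S}$ of $d\times d$ matrices, and put

$$\|x\|_z=\Big\|\sum_{s\in S}z(s)\otimes x_s\Big\|.$$

This is the maximum of $\|x\|_y$ over the components $y$ of $z$. We also write $Z_k$ for the tuple $(Z_k(s))_s$.

**Definition 6.** For $0\le j\le p$ put $D_j=(\mu r)^jD$ and $\theta_j=(2r)^{j+1}D$. A subgraph $z$ of some $Z_l$ with $l\ge n$ is *$(j,n)$-thin* if

(i) its degrees are at most $D_j$, and

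(ii) for each $m\le n$, at most $\theta_j^{\ell_m}$ of the $m$-bad paths in $z$ start at any one vertex.

Let $\mathcal F_j(n)$ be the set of $(j,n)$-thin graphs with at most $|V(G_{N(n)+1})|$ vertices.

Thinness passes to subgraphs and to smaller values of $n$. Also $Z_n\in\mathcal F_0(n)$, by (a), and $\mathcal F_j(n)$ is finite up to isomorphism of coloured graphs.

**Lemma 7.** *If $j<p$ and $z$ is $(j,N(n))$-thin, then for every tuple $x$,*

$$\|x\|_z\le\frac\mu r\,\max\{\|x\|_y:y\in\mathcal F_{j+1}(n)\}.$$

*Proof:* Choose $m$ uniformly in $\{1,\dots,N(n)\}$. Call a vertex $v$ of $z$ *overloaded* if $z\cap H_m$ violates one of the conditions for $(j+1,n)$-thinness at $v$.

For $k\le n$, property (b) bounds the expected number of $k$-bad paths from $v$ in $z\cap H_m$ by

$$2r^{\ell_k}\theta_j^{\ell_k}=2^{1-\ell_k}\theta_{j+1}^{\ell_k}.$$

So condition (ii) fails at $v$ with probability at most $2^{1-D}$.

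Let $d\le D_j\le D$ be the degree of $v$ in $z$, and let $\Delta$ be its degree in $z\cap H_m$. Applying (b) to paths of length one and two gives

$$\mathbb E(\Delta-rd)^2\le\frac3D\,r^2d^2+\Big(1+\frac1D\Big)rd\le5rD_j.$$

By Chebyshev's inequality, $\Delta>\mu rD_j$ with probability at most $5/((\mu-1)^2rD_j)$. This is at most $5/((\mu-1)^2r^pD)$.

Delete from $z\cap H_m$ all edges meeting an overloaded vertex. By (b) and (1), each edge of $z$ survives with probability at least $r/\mu$. Discard further edges independently, so that each survives with probability exactly $r/\mu$. The resulting random graph $z'$ satisfies $\mathbb E\,z'(s)=(r/\mu)z(s)$ for all $s$. By (2), its components belong to $\mathcal F_{j+1}(n)$. The triangle inequality now gives the result. $\Box$

**Lemma 8.** *If $n>k$, $\ell_n\ge t_k$ and $y$ is $(j,n)$-thin, then $\|Z_k\|_y\le4(\theta_jD_j)^{1/2}$.*

*Proof:* Write $\theta=\theta_j$, so that $\theta\ge1$. The operator $\sum_sy(s)\otimes Z_k(s)$ is the $0$–$1$ matrix of a bipartite graph $\Pi$, whose edges are the pairs of equally coloured edges of $y$ and $Z_k$. The projections of $\Pi$ to $y$ and to $Z_k$ are injective on the edges at each vertex. In particular the degrees of $\Pi$ are at most $D_j$.

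We claim that every nonempty subgraph $F$ of $\Pi$ has a vertex of degree at most $4\theta$. Suppose not. We use a counting device familiar in pattern avoidance (see [15]). Let $c_t$ be the number of paths of length $t$ in $F$ whose image in $y$ is $n$-good. Then $c_0>0$, and we show inductively that $c_{t+1}\ge2\theta c_t$.

Each path counted by $c_t$ has at least $3\theta$ extensions by one edge. An extension which is not counted by $c_{t+1}$ consists, for some $m\le n$, of a path counted by $c_{t+1-\ell_m}$ followed by a path with $m$-bad image. There are at most $\theta^{\ell_m}$ choices for the latter. Summing over the $m\le n$ with $\ell_m\le t+1$, we obtain

$$c_{t+1}\ge3\theta c_t-\sum_m\theta^{\ell_m}c_{t+1-\ell_m}\ge\Big(3\theta-2\theta\sum_m2^{-\ell_m}\Big)c_t\ge2\theta c_t.$$

Thus $y$ contains an $n$-good path of length $t_k$ with the same colours as a path in $Z_k$. Now $y\subseteq Z_l$ for some $l\ge n$, and the path is $l$-good because $t_k\le\ell_n$. This contradicts (c) and proves the claim.

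Repeatedly remove from $\Pi$ a vertex of degree at most $4\theta$, assigning its remaining edges to it. The edges assigned to vertices of the first class give a matrix with row sums at most $4\theta$ and column sums at most $D_j$. Its norm is at most $(4\theta D_j)^{1/2}$. The same bound holds for the other edges, with rows and columns exchanged. $\Box$

We now combine the $p+1$ families, with weights slightly smaller than those suggested by Lemma 7. This costs only a factor $\mu^3$ in part (i) below, while the reduction accumulates over the $p$ steps to give part (iii).

**Proposition 9.** *Let $\lambda>1$ and $0<\delta<1$. There exist a finite set $S$, matrix norms $|\cdot|_1,|\cdot|_2,\dots$ on $\mathbb C^S$, each induced by a linear embedding in a digraph algebra, and $S$-tuples $b_1,b_2,\dots$ of contractive matrices, such that*

*(i) $\delta\max_s\|x_s\|\le|x|_l\le\lambda|x|_n$ for all tuples $x$ and all $l\ge n$,*

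*(ii) $|b_n|_n\ge1/2$ for all $n$,*

*(iii) $|b_k|_n\le\delta$ for all $n>k$.*

*Proof:* Carry out the construction with $\mu^3\le\lambda$. Put $\omega_j=D^{-1}(\mu^2r)^{-j}$, so that $\omega_jD_j=\mu^{-j}$. Define $|x|_n$ to be the maximum of the numbers

$$\delta\|x_s\|\quad(s\in S),\qquad\qquad\omega_j\|x\|_y\quad(0\le j\le p,\ y\in\mathcal F_j(n)).$$

These norms are induced by an embedding in a finite direct sum of digraph algebras.

Let $l\ge N(n)$ and $z\in\mathcal F_j(l)$. If $j<p$, then Lemma 7 gives

$$\omega_j\|x\|_z\le\frac\mu r\,\frac{\omega_j}{\omega_{j+1}}\,|x|_n=\mu^3|x|_n.$$

If $j=p$, then by König's theorem the edges of $z$ split into at most $D_p$ matchings, and so

$$\omega_p\|x\|_z\le\mu^{-p}\max_s\|x_s\|\le|x|_n.$$

Hence $|x|_l\le\lambda|x|_n$ for $l\ge N(n)$.

Suppose that $G_n$ has $h$ vertices in each class. The compression of $\sum_sZ_n(s)\otimes Z_n(s)$ to the pairs $(v,v)$ is the $0$–$1$ matrix of $Z_n$. It has at least $Dh/2$ nonzero entries, lying in at most $h$ rows and $h$ columns, so its norm is at least $D/2$. Hence $|Z_n|_n\ge1/2$.

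Finally let $n>k$ and $\ell_n\ge t_k$. Since $\theta_j/D_j\le2^{p+1}r=\delta^2/16$, Lemma 8 gives

$$\omega_j\|Z_k\|_y\le4\omega_jD_j(\theta_j/D_j)^{1/2}\le\delta\qquad(y\in\mathcal F_j(n)).$$

Hence $|Z_k|_n\le\delta$. Put $b_k=Z_k$, pass to a sufficiently sparse subsequence of the indices, and renumber. $\Box$

## 2. Direct systems of spaces of matrices

Take the data of Proposition 9, and let $E_n$ be $\mathbb C^S$ with the operator space structure

$$\|x\|_{E_n}=\sup_{l\ge n}|x|_l.$$

These norms decrease with $n$, and $|x|_n\le\|x\|_{E_n}\le\lambda|x|_n$. With $\ell^\infty$ direct sums, the system

$$E_1\longrightarrow E_1\oplus E_2\longrightarrow E_1\oplus E_2\oplus E_3\longrightarrow\cdots,$$

in which each map repeats the last coordinate, is completely isometric. Let $Y_\delta$ be its limit. By Proposition 9 (i), $Y_\delta$ is the subspace of $\prod_nE_n$ consisting of the sequences which converge in $\mathbb C^S$. Finite-dimensional extensions of $c_0$-sums are a known source of failures of local reflexivity (see [10]). The new feature here is the control of the exactness constant.

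**Theorem 10.** *For every $\varepsilon>0$ there is an operator space $X$, which is the closed union of an increasing sequence of finite-dimensional subspaces $X_k$, such that*

*(i) each $X_k$ is the range of a completely contractive projection on $X$,*

*(ii) each $X_k$ is within cb-distance $1+\varepsilon$ of a subspace of a digraph algebra, so that $X$ is $(1+\varepsilon)$-exact,*

*(iii) $X$ is not $C$-locally reflexive for any $C$.*

*Proof:* Take $\lambda=1+\varepsilon$. On $Y_\delta$ the map

$$(x(1),x(2),\dots)\mapsto(x(1),\dots,x(k),x(k),x(k),\dots)$$

is a completely contractive projection onto the copy of $E_1\oplus\dots\oplus E_k$. This range is within cb-distance $\lambda$ of a subspace of a digraph algebra.

Suppose that $Y_\delta$ is $C$-locally reflexive. We show that $C\ge1/(2\delta)$. Define $u_m:\mathbb C^S\to Y_\delta$ by $u_m(x)=(0,\dots,0,x,x,\dots)$, with the first $x$ in position $m$. Let $u:\mathbb C^S\to Y_\delta^{**}$ be a point-weak\* cluster point of the $u_m$, and let $(e_s)$ be the standard basis of $\mathbb C^S$. The matrix norms of the bidual are weak\* lower semicontinuous, so Proposition 9 (iii) gives

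$$\Big\|\sum_su(e_s)\otimes b_k(s)\Big\|\le\lim_m\|b_k\|_{E_m}\le\delta\qquad\text{for every }k.$$

By local reflexivity there are nets $x_s^\alpha$ in $Y_\delta$, converging weak\* to $u(e_s)$, such that

$$\Big\|\sum_sx_s^\alpha\otimes b_k(s)\Big\|\le C\delta\qquad\text{for every }k\text{ and }\alpha.$$

Evaluate this at the $k$th coordinate. Proposition 9 (ii) gives

$$\frac12\le|b_k|_k\le C\delta+\sum_s\|x_s^\alpha(k)-e_s\|_{E_1}. \tag{3}$$

The map $\Lambda(x)=\lim_kx(k)$ from $Y_\delta$ to $\mathbb C^S$ is bounded, and $\Lambda u_m$ is the identity for every $m$. Hence $\Lambda(x_s^\alpha)\to\Lambda^{**}u(e_s)=e_s$. In (3) let $k\to\infty$ and then take the limit over $\alpha$. This gives $1/2\le C\delta$.

Now let $X$ be the $c_0$-sum of $Y_{1/2},Y_{1/3},\dots$. Let $X_k$ be the sum of the ranges of the $k$th projections in the first $k$ summands. Then (i) and (ii) hold, exactness following from the usual perturbation argument. Since $C$-local reflexivity passes to the completely contractively complemented subspaces $Y_\delta$, (iii) holds too. $\Box$

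**Corollary 11.** *The exact space $X$ is not completely isomorphic to a $1$-exact space. In particular it does not embed completely isomorphically in a nuclear operator space or in an exact C\*-algebra.*

*Proof:* Local reflexivity is invariant under complete isomorphism, and $1$-exact spaces are locally reflexive [4]. Subspaces of nuclear operator spaces and of exact C\*-algebras are $1$-exact. $\Box$

**Weighted regular systems**

Local reflexivity cannot obstruct the embedding of a completely isometric limit of digraph spaces, since such a limit is $1$-exact. We now find a different obstruction. Call a map between digraph spaces *weighted regular* if it satisfies the definition of regularity, except that the orthogonal sums of matrix units may carry positive coefficients.

Fix an integer $R\ge1$, put $q=2R+1$, and let $P\in M_q$ be the cyclic shift. Choose a decreasing sequence of finite index normal subgroups of the free group $F_R$ with trivial intersection. Let $U_1^{(\nu)},\dots,U_R^{(\nu)}$ be the images of the free generators $g_1,\dots,g_R$ in the regular representation of the $\nu$th quotient. Put

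$$V_i^{(\nu)}=P^i\otimes U_i^{(\nu)},$$

and let $M^{(\nu)}$ be the full matrix algebra containing these permutation matrices. Write $\mathrm{tr}$ for the normalised trace. Each nontrivial reduced word in the $V_i^{(\nu)}$ has trace zero for large $\nu$.

The next lemma is in the spirit of the inequalities of Junge and Pisier [6]. It uses the decomposition of free generators due to Haagerup and Pisier [5].

**Lemma 12.** *Let $B$ be a unital exact C\*-algebra and let $a_1,\dots,a_R\in B$. There is an index $\nu$ with the following property. Suppose that $\pi$ and $\rho$ are commuting unital representations of $B$ and $M^{(\nu)}$, and that $\langle\rho(b)\xi,\xi\rangle=\langle\rho(b)\eta,\eta\rangle=\mathrm{tr}(b)$ for all $b$. Then*

$$\Big|\sum_i\langle\pi(a_i)\rho(V_i^{(\nu)})\xi,\eta\rangle\Big|\le\Big(\sum_i\|\pi(a_i)\xi\|^2\Big)^{1/2}+\Big(\sum_i\|\pi(a_i^*)\eta\|^2\Big)^{1/2}+1.$$

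*Proof:* Suppose that there is a counterexample for every $\nu$, and put $\mathcal M=\prod_\nu M^{(\nu)}$. An ultraproduct of the counterexamples along a free ultrafilter gives a representation $\pi\times\rho$ of $B\otimes_{\min}\mathcal M$ and unit vectors $\xi,\eta$. For these, the left side is at least $1$ plus the sum of the two square roots.

Restrict to the subspace generated by $\xi$ and $\eta$. Let $\mathcal I$ be the ideal of sequences $(b_\nu)$ with $\mathrm{tr}(b_\nu^*b_\nu)\to0$ along the ultrafilter. Then $B\otimes\mathcal I$ annihilates this subspace. By exactness the representation factors through $B\otimes_{\min}(\mathcal M/\mathcal I)$.

The limit trace is faithful on $\mathcal M/\mathcal I$. So the classes of the sequences $(V_i^{(\nu)})_\nu$ are the canonical generators $\lambda_i$ of a copy of $C_r^*(F_R)$. After enlarging the Hilbert space we may extend the representation of $B\otimes_{\min}C_r^*(F_R)$ to $B\otimes_{\min}\mathcal B(\ell^2F_R)$.

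Let $e_i$ and $f_i$ be the projections onto the spans of the reduced words beginning with $g_i$ and $g_i^{-1}$ respectively. They are pairwise orthogonal, and $\lambda_i=e_i\lambda_i+\lambda_if_i$. The sum on the left is therefore

$$\sum_i\langle\rho(\lambda_i)\pi(a_i)\xi,\rho(e_i)\eta\rangle+\sum_i\langle\rho(f_i)\xi,\rho(\lambda_i^*)\pi(a_i^*)\eta\rangle.$$

By the Cauchy–Schwarz inequality its modulus is at most the sum of the two square roots. This is a contradiction. $\Box$

The $q\times q$ block matrix

$$K=1+\frac1{2R}\sum_{i=1}^R\big(V_i^{(\nu)}+V_i^{(\nu)*}\big)$$

is positive, and its diagonal blocks are identities. So the block Schur product map $\kappa_\nu:M_q\to M^{(\nu)}$, given by $e_{ab}\mapsto e_{ab}\otimes K_{ab}$, is unital and completely positive. The matrices $P^i$ with $|i|\le R$ have disjoint supports. Hence $\kappa_\nu$ is weighted regular and

$$\kappa_\nu(2R\,P^i)=V_i^{(\nu)}\qquad(1\le i\le R).$$

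Form the tree of finite sequences of positive integers, in which the parent of a sequence is obtained by omitting its last term. Attach the algebra $\mathbb C$ to the empty sequence. To $\sigma=(R,\nu_1,\dots,\nu_j)$, where $j\ge0$, attach

$$B_\sigma=M^{(\nu_1)}\otimes\dots\otimes M^{(\nu_j)}\otimes M_q,$$

using the objects defined above for this $R$. For $j\ge1$ let $\psi_\sigma$ be the map from the algebra of the parent to $B_\sigma$ given by

$$\psi_\sigma(b\otimes c)=b\otimes\kappa_{\nu_j}(c)\otimes1\qquad(c\in M_q).$$

For $j=0$ let $\psi_\sigma$ be the unital map from $\mathbb C$.

Enumerate the tree with parents before their children, and let $A_k$ be the direct sum of the first $k$ algebras. If $\sigma$ is the next node and $\tau$ is its parent, put $\phi_k(a)=a\oplus\psi_\sigma(a_\tau)$. These maps are unital, completely isometric and weighted regular. The limit $A$ is a nuclear operator system contained in $\prod_\sigma B_\sigma$.

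**Theorem 13.** *(i) The limit $A$ of this system of finite-dimensional C\*-algebras is not completely isomorphic to a subspace of an exact C\*-algebra.*

*(ii) The same is true of the limit of some system of triangular digraph algebras whose maps are unital, completely isometric, weighted regular algebra homomorphisms.*

*Proof:* (i) Suppose that $u:A\to B$ is a complete contraction into a unital exact C\*-algebra, with $\|u^{-1}\|_{cb}\le C$ on its range. Choose $R$ with $R/C\ge2\sqrt R+2$.

For $b\in B_\sigma$ let $[b]_\sigma\in A$ have the value $b$ at $\sigma$, the successive images of $b$ at the descendants of $\sigma$, and the value $0$ elsewhere. Its norm is $\|b\|$.

We choose a branch, starting with $\sigma_0=(R)$. Given $\sigma_{j-1}$, put

$$x_{j,i}=[1\otimes2R\,P^i]_{\sigma_{j-1}}\qquad(1\le i\le R).$$

Let $\nu_j$ be given by Lemma 12 for the elements $u(x_{j,i})$, and obtain $\sigma_j$ by appending $\nu_j$. Put

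$$y_{j,i}=[1\otimes V_i^{(\nu_j)}\otimes1]_{\sigma_j},\qquad c_{j,i}=u(x_{j,i}-y_{j,i}).$$

The difference $x_{j,i}-y_{j,i}$ has norm at most $2R$. It is supported on the subtree at $\sigma_{j-1}$ and vanishes on the subtree at $\sigma_j$. These supports are disjoint for distinct $j$, so for all $d$ and all choices of signs,

$$\Big\|\sum_{j=1}^d\pm c_{j,i}\Big\|\le2R. \tag{4}$$

Fix $d$ and write $B_{\sigma_d}=M_n$. By the extension and representation theorems for completely bounded maps [12, Chapter 8], there are a unital representation $\pi$ of $B$ on a Hilbert space $H$ and isometries $\xi,\eta:\mathbb C^n\to H$ such that

$$x_{\sigma_d}=C\,\eta^*\pi(u(x))\xi\qquad(x\in A).$$

Give the operators $\mathbb C^n\to H$ the inner product $\langle\zeta,\zeta'\rangle=\mathrm{tr}(\zeta'^*\zeta)$, with norm $\|\cdot\|_2$. For an $R$-tuple $a$ in $B$ define the seminorms

$$\alpha(a)=\Big(\sum_i\|\pi(a_i)\xi\|_2^2\Big)^{1/2},\qquad\beta(a)=\Big(\sum_i\|\pi(a_i^*)\eta\|_2^2\Big)^{1/2}.$$

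Let $j\le d$. The algebra $B$ acts on the left of this Hilbert space, and the $j$th tensor factor $M^{(\nu_j)}$ of $M_n$ acts by right multiplication by transposes. These actions and the vectors $\xi,\eta$ satisfy the hypotheses of Lemma 12. The value of $x_{j,i}$ at $\sigma_d$ is the real unitary $V_i^{(\nu_j)}$ in that factor, so each inner product in the lemma equals $1/C$. Thus

$$R/C\le\alpha(u(x_j))+\beta(u(x_j))+1.$$

Since $\|y_{j,i}\|=1$, both $\alpha(u(y_j))$ and $\beta(u(y_j))$ are at most $\sqrt R$. By the choice of $R$,

$$\alpha(c_j)+\beta(c_j)\ge1\qquad(1\le j\le d).$$

On the other hand, averaging over the signs in (4) shows that $\sum_j\alpha(c_j)^2$ and $\sum_j\beta(c_j)^2$ are each at most $4R^3$. Hence $d\le16R^3$, which is absurd since $d$ is arbitrary.

(ii) Let $C_k$ be the diagonal of $A_k$, and consider the triangular digraph algebras

$$\begin{bmatrix}C_k&A_k\\0&C_k\end{bmatrix}.$$

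Since $\phi_k$ is a bimodule map for the diagonals, its entrywise application is an algebra homomorphism with the stated properties. The limit algebra contains $A$ completely isometrically as its upper right corner, so (i) applies. $\Box$

**Final remarks**

Theorem 13 (ii) shows that a non-exact C\*-envelope cannot always be removed by renorming. Every unital operator algebra which is completely isomorphic to that limit algebra, even merely as an operator space, has a non-exact C\*-envelope.

There are also $(1+\varepsilon)$-exact operator systems and unital operator algebras which are not locally reflexive. With $X$ as in Theorem 10, take

$$\begin{bmatrix}\mathbb C&X\\X^*&\mathbb C\end{bmatrix}\qquad\text{and}\qquad\begin{bmatrix}\mathbb C&X\\0&\mathbb C\end{bmatrix},$$

where $X^*$ denotes the space of adjoints. Complete contractions between the corners induce unital complete contractions between such spaces [12, Lemma 8.1]. Multiplication of the off-diagonal entries by $\lambda\ge1$ has cb-norm at most $\lambda$. So the bound on the exactness constant is preserved, and $X$ is a completely contractively complemented corner of each space.

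The building blocks in Theorem 10 are close to subspaces of matrix algebras, and the proof does not make them close to matrix algebras themselves. We do not know whether the limit of a system of matrix algebras must be locally reflexive when the compositions of the connecting maps are uniformly completely bounded.

## References

[1] G. Arzhantseva, E. Guentner and J. Špakula, Coarse non-amenability and coarse embeddings, *Geom. Funct. Anal.* 22 (2012), 22–36.

[2] G. Duchamp and D. Krob, Partially commutative Magnus transformations, *Internat. J. Algebra Comput.* 3 (1993), 15–41.

[3] E. G. Effros and U. Haagerup, Lifting problems and local reflexivity for C\*-algebras, *Duke Math. J.* 52 (1985), 103–128.

[4] E. G. Effros, N. Ozawa and Z.-J. Ruan, On injectivity and nuclearity for operator spaces, *Duke Math. J.* 110 (2001), 489–521.

[5] U. Haagerup and G. Pisier, Bounded linear operators between C\*-algebras, *Duke Math. J.* 71 (1993), 889–925.

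[6] M. Junge and G. Pisier, Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$, *Geom. Funct. Anal.* 5 (1995), 329–363.

[7] E. Kirchberg, On subalgebras of the CAR-algebra, *J. Funct. Anal.* 129 (1995), 35–63.

[8] E. Kirchberg and S. Wassermann, C\*-algebras generated by operator systems, *J. Funct. Anal.* 155 (1998), 324–351.

[9] C. Laurie and S. C. Power, On the C\*-envelope of approximately finite-dimensional operator algebras, arXiv:funct-an/9506001.

[10] T. Oikhberg and H. P. Rosenthal, Extension properties for the space of compact operators, *J. Funct. Anal.* 179 (2001), 251–308.

[11] D. Osajda, Small cancellation labellings of some infinite graphs and applications, *Acta Math.* 225 (2020), 159–191.

[12] V. I. Paulsen, *Completely Bounded Maps and Operator Algebras*, Cambridge University Press, 2002.

[13] G. Pisier, Exact operator spaces, *Astérisque* 232 (1995), 159–186.

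[14] G. Pisier, *Introduction to Operator Space Theory*, Cambridge University Press, 2003.

[15] M. Rosenfeld, Another approach to non-repetitive colorings of graphs of bounded degree, *Electron. J. Combin.* 27 (2020), P3.43.

[16] H. Sako, Finite-dimensional approximation properties for uniform Roe algebras, arXiv:1212.5900.

[17] Y. Zhao and Z. Dong, A locally reflexive and nonexact reduced group C\*-algebra, arXiv:2612.04945.
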